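# Self-organized criticality and the upper critical dimension of the Bak–Sneppen model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The random model of forgetting tunes itself to a threshold, and Alon, Elboim and Sly showed that it is critical there. The same has been conjectured since 1993 for its spatial relative, the Bak–Sneppen model. We prove that in every dimension, avalanches at the self-organized threshold are finite and obey power-law upper and lower bounds. We also identify the upper critical dimension as four. For spread-out rules in every dimension $d\ge5$, and for the nearest-neighbour rule in high dimensions, the critical duration has tail asymptotic to $Cn^{-1/2}$ and a Brownian scaling window. For $d\le4$ this mean-field behaviour fails for every symmetric finite-range rule.

## 1. Introduction

In the model of forgetting, each new memory erases the weakest stored memory if it is stronger than it. The process settles at the threshold $1-1/e$ [Sw]. Alon, Elboim and Sly [AES] proved that the number of memories below this threshold scales to a reflected Brownian motion. Their proof rests on a hidden branching process.

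The central question about such rank-driven processes is whether criticality survives when geometry destroys the branching structure. The standard model for this question is that of Bak and Sneppen [BS].

### The model

A *rule* is the law of a uniformly bounded random set $\mathcal N\subset\mathbb Z^d$ with $0\in\mathcal N$ and $|\mathcal N|=K+1\ge2$. We require it to be invariant under permutations and sign changes of the coordinates. The classical *nearest-neighbour* rule is $\mathcal N=\{0,\pm e_1,\dots,\pm e_d\}$.

Each site has a fitness. A *step at $x$* gives fresh independent $\mathrm{Exp}(1)$ fitnesses to the sites of $x+\mathcal N$, using a fresh copy of $\mathcal N$. Uniform fitnesses give the same model, by a monotone change of variables.

Start with all fitnesses equal to $+\infty$ and force a step at $0$. Thereafter always step at the site of least fitness. The *$t$-avalanche* ends after the first step at which all fitnesses exceed $t$. Let $S_t$ be its number of steps, $\xi_t$ the set of sites it refreshes, and $R_t=|\xi_t|\le1+KS_t$. Put
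$$\chi(t)=\mathbb ER_t,\qquad D(t)=\mathbb ES_t,\qquad \theta(t)=\mathbb P(S_t=\infty),$$
$$t_c=\sup\{t:\chi(t)<\infty\},\qquad \varepsilon=t_c-t.$$

### Previous results

Meester and Znamenski [MZ2, MZ3] built a rigorous theory of avalanches, following Maslov's exact equations [Ma]. Hénard [H1] recently completed their programme for the nearest-neighbour rule in all dimensions. He proved that $\theta(t)>0$ for $t>t_c$, that $\chi\le10/\varepsilon$, and that the stationary fitnesses on large tori converge to independent $t_c+\mathrm{Exp}(1)$ variables. Thus $t_c$ is the threshold that the system selects.

Power-law behaviour at that threshold, posed as a challenge in [MZ1], remained open. It was known for a random-neighbour model without geometry [MS]. For the one-sided model $\mathcal N=\{0,1\}$ on $\mathbb Z$, whose range satisfies a closed equation, Hénard [H2] proved critical finiteness and polynomial lower bounds. To my knowledge, no polynomial upper bound was known on any lattice, and critical finiteness was open even for the original model.

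The upper critical dimension has been placed, non-rigorously, at $8$ [DMV], $6$ [CDVV] and $4$ [BP].

### Results

Constants $c,C>0$ may depend on the rule unless stated otherwise.

**Theorem 1 (criticality in every dimension).** There is an absolute constant $\alpha>0$ such that, for every $d\ge1$, every rule, all $n\ge1$ and all $0<\delta\le1$,
$$cn^{-1/2}\le\mathbb P(S_{t_c}\ge n)\le Cn^{-\alpha},\qquad cn^{-1}\le\mathbb P(R_{t_c}\ge n)\le Cn^{-\alpha},$$
$$c\delta\le\theta(t_c+\delta)\le C\delta^\alpha .$$
In particular $\theta(t_c)=0$.

An avalanche on a torus agrees with ours until it wraps around. Hence the duration and range of $t_c$-avalanches on large tori converge in total variation to these laws.

**Theorem 2 (mean-field behaviour above four dimensions).** Consider any of the following rules:

- (a) the nearest-neighbour rule, with $d$ sufficiently large;
- (b) for any $d\ge5$ and $K\ge1$, the origin together with a uniform $K$-subset of $\{-L,\dots,L\}^d\setminus\{0\}$, with $L$ sufficiently large;
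- (c) for any $d\ge5$, the deterministic sets $\mathcal N$ constructed in Section 5.

There are $a,\sigma\in(0,\infty)$ such that
$$\chi(t)\sim\frac1\varepsilon,\qquad D(t)\sim\frac1{a\varepsilon},\qquad \mathbb P(S_{t_c}\ge n)\sim\sqrt{\frac2{\pi\sigma^2n}} .$$
Moreover $\mathbb P(R_{t_c}\ge n)\asymp n^{-1/2}$ and $\theta(t_c+\delta)\asymp\delta$.

For $x>0$ and $y\ge0$, take $\lfloor x\sqrt n\rfloor$ independent avalanches at level $t_c-y/\sqrt n$. Their total duration divided by $n$ converges in law to the hitting time of $-x$ by $\sigma W_u-ayu$, where $W$ is a standard Brownian motion.

The last statement is the counterpart, for excursion lengths, of the critical window in [AES, Theorem 4].

**Theorem 3 (no mean-field behaviour for $d\le4$).** For every rule, all small $\varepsilon$ and all large $n$:

- if $d\le3$, then $D(t)\ge c\,\varepsilon^{-\frac{d+6}{2d+2}}$ and $\mathbb E[S_{t_c}\wedge n]\ge c\,n^{\frac{d+6}{3d+8}}$;
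- if $d=4$, then $D(t)\ge c\,\varepsilon^{-1}(\log\frac1\varepsilon)^{1/6}$ and $\mathbb E[S_{t_c}\wedge n]\ge c\sqrt n\,(\log n)^{1/12}$.

In particular $\varepsilon D(t)\to\infty$ and $\limsup\sqrt n\,\mathbb P(S_{t_c}\ge n)=\infty$.

So the spread-out model is mean-field exactly when $d>4$. We do not treat the nearest-neighbour rule in the first few dimensions above four. Nor do we prove that critical exponents exist for $d\le4$.

### Methods and credit

Section 2 reproves known tools from [Ma, MZ2, MZ3, H1] for general rules. The new ingredients are a contraction between scales (Section 3), a martingale with nonnegative jumps that takes the role of the branching martingale of [AES] (Section 4), and an infrared bound obtained by comparison with a random walk (Section 5).

Three strategies come from percolation: the integration of a two-parameter differential inequality [AB], the triangle bootstrap [HS], and the use of hyperscaling to bound the critical dimension [CC]. A different random-walk approach to mean-field behaviour appears in [DMPS].

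## 2. Raising the level

If at most $n$ sites have been refreshed, the avalanche ends within the next $n$ steps with probability at least $e^{-(K+1)nt}$. So the number of steps made while the range is at most $n$ has an exponential tail. In particular, almost surely $S_t=\infty$ if and only if $R_t=\infty$.

Let $\mu_s$ be the law of $(\xi_s,S_s)$. At each site $x$ take an independent Poisson process of *marks* $(x,s,B,m)$ with intensity $ds\,\mu_s(dB,dm)$.

Let $\ell:\mathbb Z^d\to[0,\infty]$ be finite at finitely many sites. A mark is *reached from $\ell$* if it ends a chain of marks $(x_i,s_i,B_i,m_i)$ with
$$\ell(x_1)<s_1<s_2<\cdots,\qquad x_{i+1}\in x_i+B_i.$$
Over the reached marks with $s\le t$, let $\zeta_t(\ell)$ be the union of the sets $x+B$, and let $\Sigma_t(\ell)$ be the sum of the numbers $m$. By definition,
$$\text{a mark is reached from }\ell_1\wedge\ell_2\iff\text{it is reached from }\ell_1\text{ or from }\ell_2.\tag{1}$$

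**Lemma 4.** Run the dynamics, without a forced step, from independent fitnesses $\ell(y)+\mathrm{Exp}(1)$. Consider the set refreshed and the number of steps made until all fitnesses exceed $t$. As a process in $t$, this pair has the law of $(\zeta_t(\ell),\Sigma_t(\ell))$, with all infinite states identified.

*Proof.* Suppose all fitnesses exceed $s$ after finitely many steps. Call $y$ *live* if it has been refreshed or $\ell(y)\le s$. The steps so far depend on fitnesses above $s$ only through the fact that they exceed $s$. By lack of memory, the live sites therefore have conditionally independent $s+\mathrm{Exp}(1)$ fitnesses.

As the level rises, it thus meets the fitness of each live site at rate one. When this happens at site $x$ and level $s$, all other fitnesses exceed $s$. The ensuing steps form an independent $s$-avalanche translated by $x$.

These are the jump rates of $(\zeta,\Sigma)$. So the two processes agree in law until an infinite jump or an accumulation of jumps, after which both are infinite. ∎

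Let $\ell_A$ be $0$ on $A$ and $\infty$ elsewhere. We may take $\xi_t=\mathcal N\cup\zeta_t(\ell_{\mathcal N})$ and $S_t=1+\Sigma_t(\ell_{\mathcal N})$. If $(\bar\xi_t,\bar S_t)$ is an independent copy, then
$$\frac d{dt}\mathbb E\,\Phi(\xi_t,S_t)=\mathbb E\sum_{x\in\xi_t}\Big[\Phi\big(\xi_t\cup(x+\bar\xi_t),S_t+\bar S_t\big)-\Phi(\xi_t,S_t)\Big].\tag{2}$$
In integrated form this holds for all $t$ when $\Phi$ is bounded and constant on states of large range, since only bounded jump rates are then involved.

Write $\chi_n(t)=\mathbb E[R_t\wedge n]$ for real $n\ge1$. Primes denote derivatives in $t$.

**Lemma 5.** The function $1/\chi_n$ is $1$-Lipschitz on $[0,\infty)$, and $\frac1{K+1}\le t_c\le32$. For $t<t_c$, all moments of $S_t$ are finite, (2) holds for every $\Phi$ bounded by a polynomial in $S$, and
$$D'=\chi D,\qquad \frac{\chi^2}{64}\le\chi'\le\chi^2,\qquad \frac1\varepsilon\le\chi\le\frac{64}\varepsilon.\tag{3}$$

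*Proof.* Equation (2) gives $0\le\chi_n'\le\chi_n^2$. So $1/\chi_n$ and its limit $1/\chi$ are $1$-Lipschitz.

For $e_j=\mathbb E(S_t\wedge n)^j$, equation (2) gives $e_1'\le\chi e_1$ and $e_j'\le C_j\sum_{i=1}^je_ie_{j+1-i}$. Induction and Gronwall's lemma bound every $e_j$ for $t<t_c$, uniformly in $n$. Dominated convergence now extends (2), with a right side continuous in $t$. This yields $D'=\chi D$ and $\chi'\le\chi^2$.

For the lower bound we follow [H1]. Let $|B|\ge|A|\ge2$. In the lexicographic order or its reverse, $B$ has $b\ge|B|/4$ positive elements. If $x$ is the $j$th largest point of $A$, then $|(x+B)\setminus A|\ge b-j+1$. Summing over $j\le|A|\wedge b$ gives
$$\sum_{x\in A}|(x+B)\setminus A|\ge|A||B|/32.$$
Hence $\chi'\ge\frac1{32}\mathbb E[R\bar R;\bar R\ge R]\ge\chi^2/64$.

Thus $t_c$ is finite, and $1/\chi$ vanishes at $t_c$ by continuity. Integrating $(1/\chi)'$ and using $\chi(0)=K+1$ gives the remaining claims. ∎

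## 3. The upper bounds in Theorem 1

Put $\phi(n)=\chi_n(t_c)/n=\mathbb E[1\wedge (R_{t_c}/n)]$. We show that $\phi$ loses a fixed fraction of its value at each scale.

Fix $n\ge K+1$. Let $F=\chi_n(t_c)\ge1/t_c$ and $t=t_c-1/F$. Lemma 5 gives $\chi_n(t)\ge F/2$ and $\chi(t)\le64F$. Thus $\mathbb P(R_t>256n)\le F/(4n)$, and
$$\mathbb E[R_t\wedge n;\ R_t\le256n]\ge F/4.\tag{4}$$

Condition on $\xi_t$, with $R_t\le256n$. Call a mark with level in $(t,t_c]$ *small* if $|B|\le n$, and *large* otherwise. Let $\xi^*$ be the set grown from $\xi_t$ using only small marks. Counting chains gives
$$\mathbb E\big[|\xi^*|\,\big|\,\xi_t\big]\le R_t\exp\int_t^{t_c}\mathbb E[R_s;R_s\le n]\,ds\le eR_t\le700n.$$
So $|\xi^*|\le1400n$ with probability at least $1/2$.

The large marks are independent of $\xi^*$. Their mean number per site is
$$\int_t^{t_c}\mathbb P(R_s>n)\,ds\le\frac1F\cdot\frac Fn=\frac1n .$$
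If none lies on $\xi^*$, then $\xi_{t_c}=\xi^*$. Hence $R_{t_c}\le1400n$ with conditional probability at least $\frac12e^{-1400}$. Together with (4), this gives
$$\mathbb E[1\wedge(R_{t_c}/n);\ R_{t_c}\le1400n]\ge\tfrac18e^{-1400}\phi(n).$$
For $r\le1400n$ we have $1\wedge\frac r{2800n}\le\frac12(1\wedge\frac rn)$. Therefore
$$\phi(2800n)\le\big(1-\tfrac1{16}e^{-1400}\big)\phi(n).$$
Iterating gives $\mathbb P(R_{t_c}\ge n)\le\phi(n)\le Cn^{-\alpha_0}$, with an absolute constant $\alpha_0\in(0,1)$.

**Duration.** For $r\ge1$ let $G(t)=\mathbb E[S_t\wedge n;R_t\le r]$. By (2),
$$G'\le\chi_rG\le\min(r,64/\varepsilon)\,G,$$
so $G(t_c)\le(er)^{64}$. Consequently
$$\mathbb P(S_{t_c}\ge n)\le Cr^{-\alpha_0}+(er)^{64}/n .$$
Take $r=n^{1/65}$ and $\alpha=\alpha_0/65$.

**Survival probability.** The Lipschitz property of $1/\chi_n$ gives
$$\theta(t_c+\delta)\le\frac{\chi_n(t_c+\delta)}n\le2\phi(n)\qquad\text{if }\ \delta\chi_n(t_c)\le\tfrac12.\tag{5}$$
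For $\delta\le1/2$, take $n=1/(2\delta)$. ∎

## 4. The avalanche martingale

**Proposition 6.** Let $\Phi$ be $S_t$ or $R_t$ with $t<t_c$, or $R_t\wedge n$ with any $t>0$. For almost every such $t$,
$$\mathbb E\Phi^2\le(K+1)\,\mathbb E\Phi\cdot(t\,\mathbb E\Phi)'.\tag{6}$$
In the first two cases also $\mathbb E\Phi^2\ge\big(t(\mathbb E\Phi)'\big)^2/D$.

*Proof.* We reveal the avalanche continuously, using the locking thresholds of [MZ2].

After the forced step set $\ell=\ell_{\mathcal N}$. Raise a level $u$ from $0$ at unit speed, replacing $\ell$ by $\ell\vee u$. Each site with $\ell(y)\le u$ *rings* at rate one. When $x$ rings, replace $\ell$ by $\ell\wedge\ell_{x+\mathcal N}$, with a fresh $\mathcal N$, and reset $u$ to $0$. Stop when $u$ reaches $t$. In the third case, stop also when the range reaches $n$.

A ring is the discovery of the current minimum, so the rings are the steps after the forced one. By lack of memory, given the past, the fitnesses are always independent with laws $\ell(y)+\mathrm{Exp}(1)$.

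Let $Y$ be the martingale of conditional expectations of $\Phi$, and let $V$ be the set refreshed so far. By Lemma 4,
$$Y=\#\{\text{steps so far}\}+\mathbb E\,\Sigma_t(\ell)\qquad\text{or}\qquad Y=\mathbb E\big[|V\cup\zeta_t(\ell)|\wedge n\big].$$
Here the expectations are over the marks only, and $n=\infty$ when $\Phi=R_t$.

By (1), resetting one site $y$ can only increase these expectations. What it adds is contained in the growth from $\ell_{\{y\}}$, which is dominated by one avalanche. A step resets $K+1$ sites, so
$$0\le Y_0\le(K+1)\mathbb E\Phi,\qquad 0\le\Delta Y\le(K+1)\mathbb E\Phi .\tag{7}$$

Let $N$ be the number of rings, $\Gamma$ the time integral of the total ring rate, and $Z=N-\Gamma$. Then $\mathbb EZ^2=\mathbb EN$. This is locally bounded in $t$, and is at most $D$.

In the filtration of a marked point process with continuous compensator, martingales are purely discontinuous and jump only at the points (see [LB]). Hence
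$$\mathbb E\Phi^2=\mathbb EY_0^2+\mathbb E\sum(\Delta Y)^2,\qquad \mathbb E[\Phi Z]=\mathbb E\sum\Delta Y.\tag{8}$$

Multiplying the ring rate by $\lambda$ is equivalent to replacing $t$ by $\lambda t$. The corresponding likelihood ratio is $\lambda^Ne^{-(\lambda-1)\Gamma}$. Integrate its $\lambda$-derivative against $\Phi$. Fubini's theorem applies because $\mathbb E|\Phi Z|$ is locally bounded in $t$. We obtain
$$t(\mathbb E\Phi)'=\mathbb E[\Phi Z]\quad\text{for almost every }t.$$
Now (7) and (8) give (6), and Cauchy–Schwarz gives the lower bound. ∎

By (3) and continuity,
$$c\chi^4/D\le\mathbb ER_t^2\le C\chi^3,\qquad c\chi^2D\le\mathbb ES_t^2\le C\chi D^2.\tag{9}$$
The upper bounds hold on $[0,t_c)$ and the lower bounds on $[t_c/2,t_c)$.

### The lower bounds in Theorem 1

**Range.** For large $n$, choose $t$ with $\chi(t)=2n$. The Paley–Zygmund inequality and (9) give $\mathbb P(R_{t_c}\ge n)\ge c/n$.

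Choosing instead $\chi(t)=c\sqrt n$ with $c$ small, and using $r\wedge n\ge r-r^2/n$, gives
$$\chi_n(t_c)\ge c\sqrt n.\tag{10}$$

**Survival probability.** We have $\mathbb E(R_t\wedge n)^2\ge n^2\,\mathbb P(R_t>n)=n^2\partial_n\chi_n$ for almost every $n$. So (6) implies
$$\partial_n\log\chi_n\le(K+1)\,n^{-2}(t\chi_n)'.$$
Integrate over $t\in[t_c,t_c+\delta]$ and $n\in[1,N]$:
$$\delta\log\chi_N(t_c)\le(K+1)(t_c+\delta)\int_1^N\frac{\chi_n(t_c+\delta)}n\,\frac{dn}n.$$
Divide by $\log N$ and let $N\to\infty$. Since $\chi_n/n\to\theta$, (10) gives $\delta/2\le(K+1)(t_c+\delta)\,\theta(t_c+\delta)$.

**Duration.** Take $\Phi=S_t$ and $w=Y/D$. This martingale has mean one, and its initial value and jumps lie in $[0,K+1]$. Fix $n$, put $\Theta=4(K+1)\sqrt n$, and let $T$ be the first time that $w\ge\Theta$. Optional stopping gives
$$1\le2\Theta\,\mathbb P(T<\infty)+\mathbb E\big[\Theta\wedge(S_{t_c}/D(t))\big].$$
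Since $S_{t_c}$ is finite by Section 3, the last term tends to zero as $t\uparrow t_c$. Choose $t$ so that $\mathbb P(T<\infty)\ge1/(4\Theta)$ and $D\ge n$.

After $T$, run for $n$ more rings or until the avalanche ends. The increment of $w$ has conditional variance at most $(K+1)^2n=\Theta^2/16$. So with conditional probability at least $3/4$, we then have $w\ge\Theta/2$. On this event either $n$ rings have occurred, or $S_t=Dw\ge n$. Thus $\mathbb P(S_{t_c}\ge n)\ge3/(16\Theta)$.

This completes the proof of Theorem 1. ∎

## 5. Overlaps above four dimensions

For $t<t_c$ define
$$\tau(x)=\mathbb P(x\in\xi_t),\qquad U(z)=\mathbb E|\xi_t\cap(\xi_t+z)|,$$
$$Q(y)=\sum_x\mathbb P(x,y\in\xi_t)\,\tau(y-x).$$
Write $\langle f,g\rangle=\sum_xf(x)g(x)$ and $H=\sum_yQ(y)=\langle U,\tau\rangle$. In every dimension, (2) gives
$$\tau'=\tau*\tau-Q,\qquad \chi'=\chi^2-H,\qquad U'\le2\,\tau*U+\chi U.\tag{11}$$
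The last inequality counts the pairs with one or both points in $x+\bar\xi_t$.

Define
$$p=\frac{\tau-\mathbf 1_0}{\chi-1},\qquad J=p|_{t=0},\qquad \rho=\frac{\chi-1}{KD},\qquad v=\int_0^t(\chi(s)-1)\,ds.$$
Thus $p$ is a probability measure, $\rho(0)=1$ and $D=e^{t+v}$. Since $H=\chi+(\chi-1)\langle U,p\rangle$, (11) gives
$$\frac{d\rho}{dv}=-\frac{\langle U,p\rangle}{KD}.\tag{12}$$

Let $g$ be the law at time $v$ of a random walk that starts at $0$ and jumps at rate one, with the time-dependent step law $p$. The convolution exponential of $\int_0^t\tau\,ds$ is $Dg$.

The term $x=y$ shows that $Q\ge\tau$. Hence $(\tau-\mathbf 1_0)'\le\tau*(\tau-\mathbf 1_0)$. Iterating the integrated forms of this inequality and of the one for $U$ gives the pointwise bounds
$$\rho\,p\le J*g,\qquad U\le D^3\,U_0*g*g,\tag{13}$$
where $U_0=U|_{t=0}$.

Hats denote Fourier transforms, and $\int$ denotes the normalized integral over $[-\pi,\pi]^d$. Let $f_k(x)$ be the average of $1-\cos(k\cdot\gamma x)$ over all signed permutations $\gamma$. For a probability measure $\mu$ invariant under these maps, $\langle\mu,f_k\rangle=1-\hat\mu(k)$. Put
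$$\nabla=\frac1K\int\frac{\hat U_0\,|\hat J|}{(1-\hat J)^{9/4}},\qquad\text{where }\hat U_0=\mathbb E|\hat{\mathbf 1}_{\mathcal N}|^2 .$$

**Proposition 7.** For each $\kappa\ge5$ there is $\nabla_0>0$, depending only on $\kappa$, with the following property. Suppose that
$$\langle J,f_k^2\rangle\le\kappa\langle J,f_k\rangle^2\ \text{ for all }k,\qquad \nabla\le\nabla_0.\tag{14}$$
Then, as $t\uparrow t_c$, $\rho$ decreases to a limit $\rho_c\ge0.9$, and $\rho-\rho_c\le CD^{-1/40}$.

*Proof.* Set $\delta_0=10^{-5}/\kappa$, and work on the maximal initial interval on which $\rho\ge1-\delta_0$. Dots denote derivatives in $v$.

*Step 1: an infrared bound.* Fix $k$ with $b=1-\hat J(k)>0$, and write $f=f_k$. We claim that
$$0<\hat g(k)\le e^2\,b^{-1}e^{-0.9v}.\tag{15}$$
Let $\nu=J*g$ and
$$A=b+\int_0^v\langle p,f\rangle\,dv,\qquad B=\langle J,f^2\rangle+\int_0^v\langle p,f^2\rangle\,dv .$$
Then $\hat g(k)=e^{b-A}$, and so $\langle\nu,f\rangle=1-(1-b)e^{b-A}\ge1-e^{-A}$.

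The addition formula for the cosine and Cauchy–Schwarz give
$$\tfrac12\big(f(x+z)+f(x-z)\big)\le f(x)+f(z),\qquad \tfrac12\big|f(x+z)-f(x-z)\big|\le2\sqrt{f(x)f(z)}.$$
Squaring and adding,
$$\tfrac12\big(f(x+z)^2+f(x-z)^2\big)\le f(x)^2+6f(x)f(z)+f(z)^2.$$
Since $\dot\nu=p*\nu-\nu$ and $p$ is symmetric, we obtain successively
$$\langle\nu,f\rangle\le A,\qquad \langle\nu,f^2\rangle\le B+3A^2.$$

By (13), the measure $\nu-\rho p$ lies between $0$ and $\nu$, and its mass is at most $\delta_0$. Cauchy–Schwarz and $\rho\le1$ therefore give
$$\dot A\ge1-e^{-A}-\sqrt{\delta_0\langle\nu,f^2\rangle},\qquad \dot B\le(B+3A^2)/0.9.\tag{16}$$

Let $r=B/A^2$, which is initially at most $\kappa$. While $A\le0.1$ and $r\le2\kappa$, (16) gives $\dot A\ge0.9A$, and hence
$$\dot r\le(r+3)/0.9-1.8r.$$
This is negative for $r\ge5$. So $r\le\kappa$ and $\dot A\ge0.9A$ for as long as $A\le0.1$. When $A\ge0.1$, use $f\le2$ in (16) instead.

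In both cases $\dot A\ge0.9(1-e^{-A})$. Thus $\log(e^A-1)$ grows at rate at least $0.9$, and $e^A\ge be^{0.9v}$. This proves (15).

*Step 2: closing the bootstrap.* Use (12), (13), (15), the bound $\hat g^3\le\hat g^{9/4}$, and $D\le e^{32+v}$:
$$-\dot\rho\le\frac{D^2}{\rho K}\int\hat U_0|\hat J|\,\hat g^3\le e^{70}\,\nabla\,e^{-v/40}.$$
Choose $\nabla_0$ with $40e^{70}\nabla_0<\delta_0$. Then $\rho$ never reaches $1-\delta_0$, so the estimate holds on all of $[0,t_c)$. Integrating from $v$ to $\infty$ finishes the proof. ∎

### The rules of Theorem 2 satisfy (14)

**(a)** Here $f_k$ is constant on the support of $J$, so $\kappa=5$ works. We have $K=2d$, $\hat J=\frac1d\sum_i\cos k_i$ and $\hat U_0\le2+2K^2\hat J^2$. Since $\int\hat J^6\le15d^{-3}$, Cauchy–Schwarz gives
$$\nabla\le Cd^{-1/2}\Big(\int(1-\hat J)^{-9/2}\Big)^{1/2},$$
with $C$ absolute. The last integral is finite for $d=10$. By Jensen's inequality, averaging over sets of ten coordinates, it is no larger for $d>10$. So $\nabla\to0$ as $d\to\infty$.

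**(b)** Here $J=J_L$ is uniform on the punctured box. The product formula for the Dirichlet kernel gives the standard bound
$$1-\hat J(k)\ge c_d\,(1\wedge L|k|)^2.\tag{17}$$
On the box, $f_k\le C_d(1\wedge L|k|)^2$. So $\kappa$ can be taken to depend only on $d$.

Also $\hat U_0\le(K+1)^2$, and $\hat J_L(k)\to0$ for each $k\ne0$. The function $|k|^{-9/2}$ is integrable on $[-\pi,\pi]^d$ for $d\ge5$. Dominated convergence gives $\nabla\to0$ as $L\to\infty$.

**(c)** Let $q=\lfloor\sqrt L\rfloor$, and sample $z_1,\dots,z_q$ independently from $J_L$, once and for all. Let $\mathcal N$ consist of $0$ and their orbits under signed permutations. In this paragraph constants depend only on $d$.

With probability tending to one, the orbits are disjoint and each has $2^dd!$ points. Then $K=2^dd!\,q$, and $\hat J$ equals
$$\psi(k)=1-\frac1q\sum_if_k(z_i).$$
This is an average of independent bounded variables with mean $\hat J_L(k)$, and its gradient is $O(L)$. Hoeffding's inequality on a grid of mesh $L^{-2}$ gives $\sup|\psi-\hat J_L|\to0$ in probability.

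For $|k|\le1/(dL)$ we have $f_k(z_i)\ge|k|^2|z_i|^2/(3d)$, and the law of large numbers applies. So with probability tending to one, (17) holds for all $k$ with a smaller constant. On this event $\kappa$ is bounded as in (b), and
$$\nabla\le C\int\big(q^{-1}+q|\psi|^3\big)(1\wedge L|k|)^{-9/2}.$$
Now $\mathbb E|\psi|^3\le C(\hat J_L^2+q^{-3/2})$ and $\int\hat J_L^2\le L^{-d}$. So the right side has expectation $O(q^{-1/2}+qL^{-d})$, which tends to zero. For large $L$, fix any outcome satisfying (14).

## 6. Proof of Theorem 2

Put $a=K\rho_c$ and $\eta=1/160$. Proposition 7 gives $D\asymp\chi\asymp1/\varepsilon$. Then (9) gives $\mathbb ES_t^2\asymp D^3$.

By (2), $R\le1+KS$ and $KD\le\chi/0.9$,
$$(\mathbb ES^3)'=3D\,\mathbb E[RS^2]+3\,\mathbb E[RS]\,\mathbb ES^2+\chi\,\mathbb ES^3\le\tfrac{13}3\chi\,\mathbb ES^3+CD^6 .$$
Thus $(D^{-13/3}\mathbb ES^3)'\le C(D^{2/3})'$, and $\mathbb ES_t^3\le CD^5$.

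**Step 1: range is proportional to duration.** We claim that
$$\mathbb E|R_t-aS_t|\le CD^{1-\eta}.\tag{18}$$
For $s\le t$, cut the trajectory each time all fitnesses exceed $s$. Up to translation, the pieces are independent $s$-avalanches. Call their ranges and durations $R^{(i)}$ and $S^{(i)}$.

The $t$-avalanche consists of the first $N$ pieces, where $N$ is a stopping time. Wald's identity gives $\mathbb EN=D(t)/D(s)$.

Let $X=\sum_{i\le N}(R^{(i)}-1)$. Every piece after the first starts at a site already refreshed, so $X\ge R_t-1$. Moreover,
$$\mathbb E[X-(R_t-1)]=K(\rho(s)-\rho(t))D(t).$$
The variables $R^{(i)}-1-K\rho(s)S^{(i)}$ are centred, with variance at most $CD(s)^3$. Wald's second identity gives
$$\mathbb E\big(X-K\rho(s)S_t\big)^2\le CD(t)D(s)^2.$$
Combining these bounds with Proposition 7,
$$\mathbb E|R_t-aS_t|\le1+CD(t)D(s)^{-1/40}+CD(t)^{1/2}D(s).$$
Choosing $D(s)=D(t)^{1/4}$ proves (18).

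In particular $(1/D)'=-\chi/D=-a+O(\varepsilon^\eta)$. Hence
$$1/D=a\varepsilon\,(1+O(\varepsilon^\eta)),\qquad \chi\sim1/\varepsilon.\tag{19}$$

**Step 2: the second moment.** By (2),
$$\Big(\frac{\mathbb ES^2}{D^3}\Big)'=\frac2{D^3}\Big(D\,\mathbb E[(R-aS)S]+(aD-\chi)\,\mathbb ES^2\Big).$$
Since $|R-aS|\le CS$, Cauchy–Schwarz gives
$$\mathbb E\big[|R-aS|\,S\big]\le C\big(\mathbb E|R-aS|\cdot\mathbb ES^3\big)^{1/2}\le CD^{3-\eta/2}.$$
The derivative is therefore $O(\varepsilon^{\eta/2-1})$, which is integrable. So $\mathbb ES_t^2/D^3$ converges to a limit $\sigma^2$, which is positive by (9).

**Step 3: the Laplace transform.** Let $M(t,h)=\mathbb E[1-e^{-hS_t}]$. We claim that, as $(t,h)\to(t_c,0)$ with $t\le t_c$ and $h>0$,
$$h=(1+o(1))\big(a\varepsilon M+\tfrac12\sigma^2M^2\big).\tag{20}$$
By Theorem 1, $M\to0$ in this limit. Also $S_t\uparrow S_{t_c}$ almost surely as $t\uparrow t_c$, so it suffices to treat $t<t_c$.

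Equation (2) gives $\partial_tM=M\,\mathbb E[R_te^{-hS_t}]$. By (18),
$$|\partial_tM-aM\partial_hM|\le C\varepsilon^{\eta-1}M.\tag{21}$$

Fix $(t,h)$ and write $M=M(t,h)$. Set $\varepsilon_*=\max(\varepsilon,M^{1-\eta/2})$ and $s=t_c-\varepsilon_*$. Solve $h'(u)=-aM(u,h(u))$ backwards on $[s,t]$, starting from $h(t)=h$. By (21), $M(u,h(u))=M(1+O(\varepsilon_*^\eta))$ on this interval.

Write $h_*,M_*,D_*$ for the values at $u=s$. Then
$$h_*=h+a(\varepsilon_*-\varepsilon)M+O(\varepsilon_*^{1+\eta}M).\tag{22}$$

On the other hand, Taylor's formula and the moment estimates give, uniformly in $x\ge0$,
$$D_*\,M(s,x/D_*^2)=x-\tfrac12(\sigma^2+o(1))x^2+O(x^3).$$
The left side increases in $x$, and $D_*M_*\le CM^{\eta/2}\to0$. So $x=h_*D_*^2$ tends to zero, and we may invert the expansion. Using (19),
$$h_*=\frac{M_*}{D_*}+\tfrac12(\sigma^2+o(1))M_*^2=a\varepsilon_*M+\tfrac12(\sigma^2+o(1))M^2+O(\varepsilon_*^{1+\eta}M).$$
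Compare this with (22). Since $\varepsilon_*^{1+\eta}=o(\varepsilon+M)$, we obtain (20).

**Step 4: conclusions.** At $t_c$, (20) reads $M\sim\sqrt{2h}/\sigma$. Karamata's Tauberian theorem and the monotone density theorem [Fe, XIII.5] give the stated tail of $S_{t_c}$.

Equation (20) also shows that $\sqrt n\,M(t_c-y/\sqrt n,\lambda/n)$ converges to the positive root $z$ of $ayz+\frac12\sigma^2z^2=\lambda$. So the Laplace transform of the rescaled total duration tends to $e^{-xz}$. This is the transform of the stated hitting time.

Since $R\le(K+1)S$, we have $\mathbb P(R_{t_c}\ge n)\le Cn^{-1/2}$ and $\chi_n(t_c)\le C\sqrt n$. By (10),
$$c\sqrt{jn}\le\chi_{jn}(t_c)\le C\sqrt n+jn\,\mathbb P(R_{t_c}\ge n).$$
A large constant $j$ gives the matching lower bound.

Finally, (5) with $n=c\delta^{-2}$ gives $\theta(t_c+\delta)\le C\delta$. The reverse bound is part of Theorem 1. ∎

## 7. Proof of Theorem 3

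We compare the volume that (9) forces on an avalanche with the space available to it. In this section $|x|$ is the sup norm.

Set $\mathcal L=D/\sqrt\chi$. By (3), $(\mathcal L^2)'\ge D^2$, and in particular $\mathcal L\ge c$.

Let $m_j=\sum_xx_1^{2j}\tau(x)$. From $\tau'\le\tau*\tau$ and symmetry, for $j\ge1$,
$$(m_j/D^2)'\le C_jD^{-2}\sum_{0<i<j}m_im_{j-i}.$$
We claim that $m_j\le C_jD^2\mathcal L^{2j-2}$. For $j=1$ the sum is empty, which gives the claim. For $j\ge2$, the right side is inductively at most $CD^2\mathcal L^{2j-4}\le C(\mathcal L^{2j-2})'$, and we integrate.

Since $D^2=\chi\mathcal L^2$, Jensen's inequality yields
$$\sum_x|x|^q\tau(x)\le C_q\,\chi\mathcal L^q\qquad(q\ge0).\tag{23}$$
Counting each pair of points by its point of larger norm, we also have
$$\mathbb E\,\#\{(x,y)\in\xi_t^2:|x|\vee|y|\ge r\}\le2\sum_{|x|\ge r}(2|x|+1)^d\tau(x).\tag{24}$$
From now on, $t\ge t_c/2$.

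**Dimensions $d\le3$.** Take $r=0$ in (24). With (9) and (23), this gives $c\chi^4/D\le C\chi\mathcal L^d$. Equivalently,
$$D\ge c\,\chi^{(d+6)/(2d+2)}.\tag{25}$$

**Dimension $d=4$.** Let $\varrho=\chi/D$. By (11), $(\log\varrho)'=-H/\chi$. So $\varrho$ is decreasing and at most $K+1$.

The function $U$ increases with $t$, and $U\le\chi$. Hence (11) gives
$$H'\ge\langle U,\tau'\rangle\ge\langle U,\tau*\tau\rangle-\chi H=\mathbb E\|\mathbf 1_{\xi_t}*\tau\|_2^2-\chi H.\tag{26}$$

Take $r=C_1\mathcal L\varrho^{-1/4}$, so that $r^4=C_1^4\chi^2\varrho^{-5}$. Let $\Lambda_r=\{x:|x|<r\}$. By (23) with $q=24$, the right side of (24) is at most
$$C\chi\mathcal L^{24}r^{-20}=CC_1^{-20}\chi^3\varrho .$$
Meanwhile $\mathbb ER_t^2\ge c\chi^3\varrho$ by (9). For a large constant $C_1$ we therefore have $r\ge1$ and
$$\mathbb E|\xi_t\cap\Lambda_r|^2\ge c\chi^3\varrho,\qquad \sum_{x\in\Lambda_r}\tau(x)\ge\chi/2 .$$

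The sum of $\mathbf 1_{\xi_t}*\tau$ over $\Lambda_{2r}$ is at least $\frac12\chi|\xi_t\cap\Lambda_r|$. By Cauchy–Schwarz,
$$\mathbb E\|\mathbf 1_{\xi_t}*\tau\|_2^2\ge c\chi^5\varrho/r^4\ge c\chi^3\varrho^6.$$
Then (26) gives $(DH)'\ge cD\chi^3\varrho^6=c\varrho^8D^2D'$.

Integrate from $t_c/2$, using that $\varrho$ decreases. For $t$ near $t_c$ we get $DH\ge c\varrho^8D^3$, that is, $H\ge c\varrho^6\chi^2$. Hence $(\varrho^{-6})'\ge c\chi=c(\log D)'$. So, near $t_c$,
$$D\ge c\,\chi(\log D)^{1/6}.\tag{27}$$

**Conclusion.** Since $\chi\ge1/\varepsilon$, (25) and (27) give the stated bounds on $D$.

For every $t<t_c$, (9) gives
$$\mathbb E[S_{t_c}\wedge n]\ge D-\mathbb ES_t^2/n\ge D\,(1-C\chi D/n).$$
Choose $t$ so that $D=c_1n^{(d+6)/(3d+8)}$ if $d\le3$, or $D=c_1\sqrt n\,(\log n)^{1/12}$ if $d=4$. For small $c_1$, (25) and (27) make the last factor at least $1/2$. ∎
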